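\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\hess}{\operatorname{Hess}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\pb}{\bar\partial}

\begin{document}
\title[Magnetic boundary rigidity]{Boundary rigidity for simple magnetic systems beyond the generic case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the recovery of a Riemannian metric and a magnetic potential from the boundary action function of a simple magnetic system of dimension at least three.

For the linearized problem, we prove that the magnetic ray transform of every smooth simple system is s-injective on tensors of every order. No curvature bound, convex foliation or genericity is assumed.

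For the nonlinear problem, we obtain local rigidity near every smooth simple system. We also prove that every real analytic simple system is rigid among all smooth simple systems. The proofs rest on holomorphic continuation of solutions of the transport equation in the velocity variable.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the problem}
A \emph{magnetic system} on a compact $n$-dimensional manifold $M$ with boundary consists of a Riemannian metric $g$ and a $1$-form $\alpha$. All objects are $C^\infty$ unless stated otherwise. Put $\Omega=d\alpha$ and define $Y$ by $\Omega(v,w)=g(Yv,w)$. The \emph{magnetic geodesics} are the unit speed solutions of $\nabla_{\dot\gamma}\dot\gamma=Y\dot\gamma$. Their lifts to the unit sphere bundle $SM$ are the orbits of a vector field $X$.

Following Dairbekov, Paternain, Stefanov and Uhlmann \cite{DPSU}, we call the system \emph{simple} if $\p M$ is strictly convex with respect to magnetic geodesics and the magnetic exponential map at each point is a diffeomorphism onto $M$. Then $M$ is a ball, and exactly one magnetic geodesic $\gamma_{x,y}$ runs from $x$ to $y$. The \emph{boundary action function} is
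\[
\mathbb A(x,y)=\operatorname{length}(\gamma_{x,y})-\int_{\gamma_{x,y}}\alpha,\qquad x,y\in\p M .
\]
It is the same for the \emph{gauge equivalent} systems $(\psi^*g,\psi^*\alpha+d\varphi)$, where $\psi$ is a diffeomorphism fixing $\p M$ pointwise and $\varphi|_{\p M}=0$. The boundary rigidity problem asks whether $\mathbb A$ determines a simple system up to gauge equivalence. For $\alpha=0$ this is Michel's conjecture \cite{Mi}.

Let $\mathcal P_m$ be the space of smooth functions on $SM$ whose restriction to each fiber is a polynomial of degree at most $m$, with $\mathcal P_{-1}=0$. The \emph{magnetic ray transform} $If$ of $f\in\mathcal P_m$ is the collection of its integrals over the maximal orbits of $X$. We say that $I$ is \emph{s-injective} on $\mathcal P_m$ if $If=0$ implies $f=Xp$ for some $p\in\mathcal P_{m-1}$ vanishing on $\p(SM)$. The case $m=2$ is the linearized rigidity problem.

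For surfaces, rigidity was proved in \cite{DPSU}, extending \cite{PU}, and s-injectivity for all $m$ in \cite{Ai}. In higher dimensions, \cite{DPSU} establishes s-injectivity for $m\le1$. For $m=2$ it treats analytic systems, generic systems, and systems obeying a curvature bound. It also proves rigidity within a conformal class, rigidity when both systems are analytic, and local rigidity near generic systems, the last in the spirit of \cite{SU}. Zhou \cite{Zh1,Zh2} obtained results under a convex foliation condition. For related problems on closed manifolds, see \cite{Be,BMR}.

When $\alpha=0$, rigidity is known near the flat metric \cite{BI} and under a convex foliation condition \cite{SUV}; see \cite{Yi} for a recent account. Simplicity does not imply the foliation condition \cite{Am}. The recent preprint \cite{TT} proves s-injectivity of the geodesic ray transform on all simple Riemannian manifolds.

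\subsection{Description of the results}
Throughout the paper, $n\ge3$. The first theorem settles the linear problem.

\begin{Theorem}\label{linear}
For every simple magnetic system and every $m\ge0$, the magnetic ray transform is s-injective on $\mathcal P_m$.
\end{Theorem}

It removes the genericity assumption from \cite[Theorem 6.5]{DPSU} for smooth systems.

\begin{Theorem}\label{local}
There is an integer $k$ such that every simple magnetic system on $M$ has a $C^k$ neighborhood in which any two systems with the same boundary action function are gauge equivalent.
\end{Theorem}

The third theorem is global. In contrast with \cite[Theorem 6.2]{DPSU}, only one system is assumed analytic. It therefore gives a $C^\infty$ dense set of systems that are rigid among all simple ones.

\begin{Theorem}\label{analytic}
Let $(g,\alpha)$ be a simple magnetic system that is real analytic in a neighborhood of $M$. Every smooth simple magnetic system on $M$ with the same boundary action function is gauge equivalent to $(g,\alpha)$.
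\end{Theorem}

We do not solve the rigidity problem for two arbitrary smooth systems, which contains Michel's conjecture. The proof of Theorem \ref{analytic} uses the manifold of complex magnetic geodesics of $(g,\alpha)$, and we have no substitute for it in the smooth case.

In section \ref{sec-cont}, we study a solution $u$ of $Xu=f$ that vanishes on one side of a hypersurface of $M$. The hypersurface need only be strictly convex in a single direction $v_*$. Since the flow is not reversible, it may be concave in the direction $-v_*$. We show that the germ of $u$ at $v_*$ extends holomorphically to the whole complex quadric containing the unit sphere, and hence is a polynomial.

In section \ref{sec-lin}, we show that the absence of conjugate points always supplies such a hypersurface, and we prove Theorem \ref{linear}. Section \ref{sec-rig} treats the nonlinear problem. Two Carleman estimates are proved in the appendix.

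The plan of reducing s-injectivity to local statements on the sphere bundle is due to \cite{TT}. We know the main statements of that preprint but not its proofs, which may overlap with ours when $\alpha=0$. None of its results is used here. Our bundle of quadrics is a higher-dimensional relative of the transport twistor space of \cite{BP}. The continuation lemmas are modeled on the theorems of Hartogs and Lewy and on \cite{HT}. Exponential weights in the frequency variable are familiar from \cite{Ta,Ma}. The recovery of points as compact submanifolds of a space of complex geodesics follows \cite{Ko,Le}.

\section{Holomorphic continuation in the velocity}\label{sec-cont}

This section is local in $M$ and does not use simplicity.

\subsection{The bundle of quadrics}
Let $Z$ be the bundle with fibers
\[
Z_x=\{[v_0:v]\in\mathbb P(\C\oplus T_x^{\C}M):\ g(v,v)=v_0^2\}.
\]
The real points $[1:v]$ of $Z_x$ form $S_xM$, and an orthonormal frame trivializes $Z$. A function, section or map on an open subset of $Z$, or of $\R^n\times\C^{n-1}$, is \emph{admissible} if it is smooth, and holomorphic in the fiber variable. Admissibility on a set means admissibility in a neighborhood of it.

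The vector field
\[
X=v^i\p_{x^i}+(v_0Y^i_jv^j-\Gamma^i_{jk}v^jv^k)\p_{v^i}
\]
is tangent to the cone $g(v,v)=v_0^2$. It maps admissible sections of $\mathcal O(k)$, that is, functions homogeneous of degree $k$ in $(v_0,v)$, to admissible sections of $\mathcal O(k+1)$. Near real points we set $v_0=1$ and recover the generator of the flow. Global holomorphic sections of $\mathcal O(k)$ on a quadric are homogeneous polynomials. Thus $\mathcal P_k$ consists precisely of the admissible sections defined on whole fibers.

Let $x=(s,t)\in\R\times\R^{n-1}$ be coordinates. Near a unit vector with $ds(v)\ne0$, the slope $z=dt(v)/ds(v)$ is a fiber coordinate. After dividing by $ds(v)$ we have
\begin{equation}\label{graph}
X=\p_s+z\cdot\p_t+F(x,z)\cdot\p_z .
\end{equation}
Whenever we divide an equation $Xu=f$ by a nonvanishing factor, we keep the letters $X$ and $f$. The function $F$ is real for real $z$. It is a cubic polynomial in $z$ plus $|(1,z)|_g$ times a quadratic one. Hence it is admissible in a strip $|\Im z|\le c$, where it is $O(\langle z\rangle^3)$ together with its $x$-derivatives.

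\begin{Lemma}\label{smooth}
Let $u(x,z)$ be holomorphic in $z$ near a real point, with values in $L^2_x$, and smooth in $(x,z)$ for real $z$. Then $u$ is admissible near that point.
\end{Lemma}

\begin{proof}
Multiply by a cutoff in $x$ and take the Fourier transform in $x$. The result is bounded for complex $z$ and is $O(|\xi|^{-\infty})$ for real $z$. By the two-constants theorem, it is $O(|\xi|^{-\infty})$ on a smaller complex neighborhood.
\end{proof}

Fix a point $x_0$ and a function $\rho$ with $\rho(x_0)=0$, $d\rho(x_0)\ne0$. Put
\[
Q=Z_{x_0},\qquad S=S_{x_0}M,\qquad Q_0=\{[v_0:v]\in Q:\ d\rho(v)=0\}.
\]
We consider the problem
\begin{equation}\label{cauchy}
Xu=f,\qquad u=0\ \text{ for }\rho\le0,
\end{equation}
where $f$ is an admissible section of $\mathcal O(k+1)$ that vanishes for $\rho\le0$. It need only be defined near the part of $Q$ under discussion. A \emph{solution at} $q\in Q$ is a germ at $(x_0,q)\in Z$ of an admissible section satisfying \eqref{cauchy}. Such germs obey the identity principle on $Q$, and both conditions in \eqref{cauchy} persist under continuation. A \emph{solution on} a subset of $Q$ is a section of this sheaf of germs. On a compact subset it is represented by an admissible section in a neighborhood in $Z$.

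\subsection{Analyticity near a convex direction}

\begin{Proposition}\label{cap}
Suppose that $v_*\in S$ and
\begin{equation}\label{convex}
X\rho=0,\qquad X^2\rho<0\qquad\text{at }(x_0,v_*).
\end{equation}
Let $f$ be admissible near $v_*$. Then every smooth function satisfying \eqref{cauchy} near $(x_0,v_*)$ in $SM$ is the restriction of a solution at $v_*$.
\end{Proposition}

\begin{proof}
Use \eqref{graph} with $x_0=0$. By \eqref{convex}, $\rho<0$ on the orbit of $v_*$ for small $s\neq0$. A dilation of $x$ replaces $F$ by $TF(Tx,z)$, with $T$ small. So we may assume that $F$ is as small as we please, and that $u$ vanishes near both ends of the tube formed by the orbits
\[
(s,t_q(s),z_q(s)),\qquad |s|\le1/4,\quad q\in\mathcal B .
\]
Here $\mathcal B$ is a small ball of initial values, centered at that of $v_*$.

Put $r=r(q)=c\operatorname{dist}(q,\p\mathcal B)$ and
\[
u_q(s,t,z)=u\big(s,\,t_q(s)+rt,\,z_q(s)+rz\big).
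\]
In the new variables $X$ retains the form \eqref{graph}, with $F$ replaced by
\[
r^{-1}\big(F(s,t_q+rt,z_q+rz)-F(s,t_q,z_q)\big).
\]
For small $c$, these functions satisfy the hypotheses of Lemma \ref{carl1} uniformly in $q$. We use the notation of that lemma.

Let $K_q,K'_q$ be the boxes $K,K'$ written in the old variables. For small $c$, $K_q$ lies in the tube, and $r(q)/2\le r(q')\le2r(q)$ whenever the orbit $q'$ meets $K_q$. Since the flow is bi-Lipschitz, $K_q$ is covered by a bounded number of boxes $K'_{q'}$ with such $q'$. The finite numbers $N_k=\sup_q r(q)^{n-1}\|u_q\|_{k,K}$ therefore satisfy
\[
N_k\le C2^k\sup_q r(q)^{n-1}\|u_q\|_{k,K'}\le C2^k\big(4^{-k}N_k+C^k\big)
\]
for large even $k$. Hence $N_k\le C_1^k$. Thus $\|\p_z^\nu u\|_{L^2}\le C^{|\nu|+1}\nu!$ near $(x_0,v_*)$, and Lemma \ref{smooth} applies.
\end{proof}

\subsection{Continuation along half-conics}
A real $2$-plane in $T_{x_0}M$ determines a conic in $Q$, consisting of the points $[v_0:v]$ with $v$ in the complexified plane. A great circle of $S$ divides this conic into two open discs, which we call \emph{half-conics}. If $[v_0:v]\in Q\setminus S$, then $\Re v$ and $\Im v$ are independent, so the point lies on exactly one half-conic. A half-conic is either contained in $Q_0$ or disjoint from it. In the second case we call it \emph{transversal}.

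\begin{Lemma}\label{conic}
Let $\Delta$ be a transversal half-conic, and let $f$ be admissible near $q_1\in\Delta$. Then $q_1$ has a neighborhood $V$ in $\Delta$ such that every solution at a point of $V$ continues to a solution on $V$.
\end{Lemma}

\begin{proof}
Let $q=[v_0:v]\in\Delta$ be close to $q_1$. Choose coordinates $x=(w,y)\in\C\times\R^{n-2}$ centered at $x_0$, such that $\Re w=\rho$, $dw(v)=0$, and $dy$ annihilates the plane of $\Delta$. Divide $X$ by its $\p_{\bar w}$-coefficient and let $z'$ be the resulting coefficient of $\p_y$. On $Q$, the components of $z'$ are independent defining functions of $\Delta$. Complete them to fiber coordinates $z=(\zeta,z')$ centered at $q$. In a trivialization of $\mathcal O(k)$, the operator takes the form
\begin{equation}\label{normal}
L=\p_{\bar w}+z'\cdot\p_y+a\,\p_w+b\cdot\p_z+e
\end{equation}
with admissible coefficients and $a(0,0)=0$. All choices are uniform in $q$.

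Suppose we have a solution on $\{|\zeta|\le r,\ z'=0\}$. Substitute
\[
w\to\delta w,\qquad y\to\delta^{3/2}y,\qquad \zeta\to r\zeta,\qquad z'\to\delta^{1/2}z'
\]
and multiply $L$ by $\delta$. The form \eqref{normal} is preserved. On bounded sets, $a=O(r)+o(1)$ and $b=o(1)$ in $C^1$ as $\delta\to0$. For $\Re w<0$ the solution extends by zero. If $r$ is at most a number $r_0$ independent of $q$, Lemma \ref{carl2} extends the solution to $\{|\zeta|\le(1+\vartheta)r,\ z'=0\}$. After finitely many steps we reach the radius $r_0$.
\end{proof}

\subsection{An extension lemma}
Each step in the last proof shrinks the neighborhood of $x_0$. To reach the boundary of a half-conic we need a sharper tool.

We return to \eqref{graph} and write $z=\sigma+i\beta$. Let $\p,\pb$ denote derivatives in an auxiliary variable $w\in\C$. A \emph{disc} through a point $P$ with $\beta\ne0$ is a germ $\Lambda:w\mapsto(s,t,z)$ with $\Lambda(0)=P$ and
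\[
\pb s(0)=1,\qquad \pb t=z\,\pb s+O(|w|^2),\qquad \pb z=F\,\pb s+O(|w|^2).
\]
For any smooth function $U$ we then have
\begin{equation}\label{chain}
\pb(U\circ\Lambda)=(XU)\,\pb s+U_{\bar z}\cdot\pb\bar z+O(|w|^2).
\end{equation}

For every $\lambda\in\C$ there is a disc such that, at $w=0$,
\begin{equation}\label{jets}
\begin{gathered}
\p z=B:=\Re F+\lambda\beta,\qquad \p\pb s=\kappa:=-\Im\lambda,\\
\p\pb z=\kappa F+F_s+F_t\bar z+F_zB .
\end{gathered}
\end{equation}
Indeed, $B+\kappa z$ is real at $P$. With coefficients evaluated at $P$, take
\[
s-s(0)=2\Re w+\kappa|w|^2,\qquad t-t(0)=\Re(2z\bar w+F\bar w^2)+(B+\kappa z)|w|^2 .
\]
The linear part of $z(w)$ is $Bw+F\bar w$. The equation for $\pb z$ determines the coefficients of $|w|^2$ and $\bar w^2$, while that of $w^2$ is free.

Let $R$ be a real function with $\beta\cdot R_z\neq0$ at $P$. Then $\p(R\circ\Lambda)(0)$ is affine in $\lambda$ with slope $\beta\cdot R_z$. So it vanishes for one value of $\lambda$, and we call the corresponding disc \emph{tangent}.

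\begin{Lemma}\label{lewy}
Suppose that $\beta\cdot R_z\ne0$ at $P$, and that $c:=\p\pb(R\circ\Lambda)(0)>0$ for a tangent disc. Let $f$ be admissible near $P$. Then every admissible solution of $Xu=f$ on $\{R>R(P)\}$ extends admissibly to a neighborhood of $P$.
\end{Lemma}

\begin{proof}
Using the free coefficient, arrange that $R\circ\Lambda=R(P)+c|w|^2+O(|w|^3)$. Since $\beta\neq0$, there are base coordinates $(w,y)$ in which $\Lambda(w)=(w,0,z(w))$. Divide $X$ by $X\bar w$, and put
\[
z'=Xy,\qquad \zeta=-2R_z(P)\cdot(z-z(w))-R_y(P)\cdot y .
\]
At $P$ the fiber differential of $z'$ has kernel $\C\beta$. Hence $(\zeta,z')$ are admissible fiber coordinates, in which $X$ has the form \eqref{normal}. By \eqref{chain}, the functions $z'$, $Xw$ and $X\zeta$ are $O(|w|^2)$ on $\Lambda$, and $Xz'$ is $O(|w|)$ there. Moreover, with $\ell=|y|+|\zeta|+|z'|$,
\[
R-R(P)=-\Re\zeta+c|w|^2+O(|w|^3+\ell|w|+\ell^2).
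\]

Let $\vartheta$ be as in Lemma \ref{carl2}. Substitute
\[
w\to\delta w,\quad y\to\delta^{5/2}y,\quad z'\to\delta^{3/2}z',\quad
\zeta\to\frac{c\delta^2}{20}\Big(\zeta-1-\frac\vartheta2\Big)
\]
and multiply $X$ by $\delta$. The form \eqref{normal} is preserved, with $a,b=O(\delta^{1/2})$ in $C^1$ on bounded sets. The function $R-R(P)$ becomes a positive multiple of
\[
20|w|^2+1+\vartheta/2-\Re\zeta+o(1).
\]
This is positive for $|\zeta|\le1$, and also for $|\zeta|\le3$, $|w|\ge1/2$. Lemma \ref{carl2} extends $u$ to a neighborhood of $P$, which is the point $\zeta=1+\vartheta/2$. The extension agrees with $u$ on $\{R>R(P)\}$ near $P$, because $R$ is decreasing in $\Re\zeta$.
\end{proof}

\subsection{Boundary values}
Let $v\in S\setminus Q_0$ lie on the boundary of a half-conic $\Delta$. Choose coordinates \eqref{graph} with $s=\rho$, in which $(x_0,v)$ is the origin and, writing $z=(z_1,z')$, the half-conic is $\{z'=0,\ \beta_1>0\}$ near $v$. Let $f$ be admissible near $v$. For real $z$ near $0$, problem \eqref{cauchy} has a unique smooth solution $u_\R$, obtained by integrating along orbits.

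\begin{Proposition}\label{edge}
A solution $u$ on the part of $\Delta$ near $v$ extends admissibly to a wedge
\[
|x|<c,\qquad|\sigma|<c,\qquad|\beta'|<c\beta_1<c^2,
\]
in which $u(x,\sigma+i\beta)=u_\R(x,\sigma)+O(|\beta|)$.
\end{Proposition}

\begin{proof}
\emph{Normalization.} Dilating $z_1$ and $t_1$, we may assume that $F$ and $f$ are admissible on $\{x=0,\ z'=0,\ |z_1|\le10\}$, and that $u$ is given on the upper half of this disc. Let $\beta_0>0$ be a small constant, fixed below and depending only on $n$. Put
\[
\mathcal D=\{|s|\le1,\ |t|\le2,\ |\sigma|\le2,\ |\beta'|\le2\beta_1,\ 0<\beta_1\le\beta_0\}.
\]
Substitute $(s,t_1,t',z')\to(\delta s,\delta t_1,\delta^{3/2}t',\delta^{1/2}z')$. For small $\delta$, the function $u$ is admissible on $\mathcal D\cap\{\beta_1=\beta_0\}$. Also $\|F\|_{C^{10}}\le\varepsilon$ on a large fixed box, with $\varepsilon$ as small as we please.

For a smooth function $k(x,\sigma)$, write $\tilde k=\sum_{|\nu|\le4}\p^\nu_\sigma k\,(i\beta)^\nu/\nu!$. Both $\tilde k_{\bar z}$ and $X\tilde k-\widetilde{Xk}$ vanish to fourth order at $\beta=0$. Fix $\chi_0(t,\sigma)\ge0$, equal to $0$ near the origin and to $1$ for $|t|+|\sigma|\ge1$. Let $\chi$ be the first integral of the real flow that equals $\chi_0$ at $s=0$. Differentiating \eqref{chain}, we find for the discs \eqref{jets} that
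\begin{equation}\label{almost}
|\p\pb(\tilde\chi\circ\Lambda)(0)|\le C|\beta|^3(1+|\lambda|^2).
\end{equation}

\emph{A barrier.} Define
\[
R=H+A\beta_1^2-\Re\tilde\chi,\qquad
H(s,\beta)=\big((s-1)^2-\tfrac12\big)\beta_1-|\beta'|^2/\beta_1 .
\]
We choose first $A\ge8$ large, then $\beta_0$ small, and then $\varepsilon$ small. Since $\Re\tilde\chi=\chi+O(|\beta|^2)$, we have $R\le4\beta_1<1$ on $\mathcal D$. Also $R<0$ on all faces of $\mathcal D$ other than $s=-1$ and $\beta_1=\beta_0$. In particular, $\mathcal D\cap\{R\ge c\}$ is compact for $c>0$. By homogeneity of $H$,
\begin{equation}\label{radial}
\beta\cdot R_\beta\ge R+\chi+(A-C)\beta_1^2>0\qquad\text{where }R\ge0 .
\end{equation}
Hence $\beta\cdot R_z\ne0$ there.

Since $F$ is real for real $z$, \eqref{jets} gives
\[
\p\beta=\frac{\lambda\beta}{2i}+O(\varepsilon|\beta|),\qquad
\p\pb\beta=O(\varepsilon)\big(|\beta|+|\lambda||\beta|^2\big).
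\]
For the second relation, note that the terms containing $\lambda$ are
\[
\kappa\big(\Im F-(\Re F_z)\beta\big)+(\Re\lambda)(\Im F_z)\beta .
\]
On $\mathcal D$ we have $H_{s\beta}\beta=H_s$, $H_{\beta\beta}\beta=0$ and $H_{\beta\beta}=O(1/\beta_1)$. The two terms $\pm\kappa H_s$ in $\p\pb H$ therefore cancel, and
\begin{align*}
\p\pb H&=2\beta_1+O(\varepsilon)\big(\beta_1+|\lambda|\beta_1^2\big),\\
\p\pb(\beta_1^2)&\ge\tfrac14|\lambda|^2\beta_1^2-C\varepsilon\big(\beta_1^2+|\lambda|\beta_1^3\big).
\end{align*}
Together with \eqref{almost}, this yields, for all $\lambda$,
\begin{equation}\label{sub}
\p\pb\big((R-j\beta_1)\circ\Lambda\big)(0)\ge\beta_1+|\lambda|^2\beta_1^2,\qquad j=0,5 .
\end{equation}

\emph{Extension.} Let $\mathcal E$ be the set of points of $\mathcal D$ to which $u$ continues from the face $\beta_1=\beta_0$ along the segment on which only $|\beta|$ varies. This set is relatively open, and the continuation is single-valued and admissible on it. It contains all points with $s<0$, where $u=0$.

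Suppose that $R$ is positive somewhere on $\mathcal D\setminus\mathcal E$. It then attains its maximum over this set at a point $P$, which must be interior to $\mathcal D$. By \eqref{radial}, \eqref{sub} and Lemma \ref{lewy}, $P\in\mathcal E$. This contradiction shows that $u$ extends to $\mathcal D\cap\{R>0\}$, which contains a wedge of the required form.

\emph{The estimate.} Put $U=u-\tilde u_\R$. The functions $XU$ and $U_{\bar z}$ are smooth up to $\beta=0$ and vanish there to fourth order. So \eqref{almost} holds for $U$ too. Choose $N$ so large that $|U|\le N\beta_0$ on the face $\beta_1=\beta_0$, and
\[
|\p\pb(U\circ\Lambda)(0)|<N(\beta_1+|\lambda|^2\beta_1^2).
\]
For real $\omega$ and small $c,\tau>0$, the function
\[
\Re(e^{i\omega}U)+N(R-5\beta_1)+\tau\log(R-c)
\]
attains its maximum on $\mathcal D\cap\{R>c\}$. At an interior point, its restriction to a tangent disc has positive Laplacian, by \eqref{sub}. The maximum is therefore attained where $s=-1$ or $\beta_1=\beta_0$, and it is nonpositive. Letting $\tau\to0$ and $c\to0$, we get $|U|\le5N\beta_1$ on $\mathcal D\cap\{R>0\}$.
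\end{proof}

\subsection{The local theorem}

\begin{Lemma}\label{unique}
Problem \eqref{cauchy} has at most one solution at each point of $Q\setminus Q_0$.
\end{Lemma}

\begin{proof}
We may assume $f=0$. At a real point, a solution restricts to $u_\R=0$ and so vanishes. At a nonreal point, it continues to the whole half-conic by Lemma \ref{conic} and the monodromy theorem. Proposition \ref{edge} extends it to a wedge with zero boundary values. Hence it vanishes.
\end{proof}

We also need a version of \eqref{cauchy} with values in a complex manifold $\mathcal N$. Let $\Pi$ be an admissible map from a neighborhood of $Q$ in $Z$ to $\mathcal N$, with $X\Pi=0$ for $\rho\le0$. Consider
\begin{equation}\label{cauchy2}
X\Pi'=0,\qquad\Pi'=\Pi\ \text{ for }\rho\le0 .
\end{equation}
Near any point of $Q$, in a holomorphic chart of $\mathcal N$, this is \eqref{cauchy} for the components of $u=\Pi'-\Pi$, with $f=-X\Pi$. Thus all the preceding results apply to it.

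\begin{Proposition}\label{whole}
Consider either \eqref{cauchy} with $f$ admissible on $Q$, or \eqref{cauchy2}. A solution at a point $v_*\in S\cap Q_0$ continues to a solution on $Q$.
\end{Proposition}

\begin{proof}
Call a point of $Q$ \emph{good} if there is a solution at it. The good set is open. By Lemma \ref{unique}, the solutions at good points outside $Q_0$ fit together. By Lemma \ref{conic}, a transversal half-conic consists of good points as soon as its closure contains one.

There is a good point $v_1\in S\setminus Q_0$ near $v_*$. Given $v\in S\setminus Q_0$, take a great circle through $v$ and $v_1$. Both half-conics that it bounds are good. By Proposition \ref{edge}, the solutions on them extend to two opposite wedges at $v$, with the same continuous boundary value $u_\R$. The edge-of-the-wedge theorem \cite{Ru} extends $u_\R(x,\cdot)$ to a complex neighborhood of $v$. Both the neighborhood and the bound on the extension are independent of $x$. By Lemma \ref{smooth}, $v$ is good. Every transversal half-conic has such a point $v$ on its boundary. We obtain a solution on $Q\setminus Q_0$, which agrees with the given one near $v_*$.

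The set of points of $Q_0$ across which this solution extends is open and contains $v_*$. It is also closed. Near a limit point, take coordinates $(\zeta,z')$ with $Q_0=\{\zeta=0\}$. The solution is defined on a compact Hartogs figure
\[
\{|\zeta|=r,\ |z'|\le r\}\cup\{|\zeta|\le r,\ |z'-z'_0|\le r'\},\qquad |z_0'|+r'<r,
\]
for all $x$ near $x_0$. The Cauchy integral in $\zeta$ extends it to the limit point. Since $n\ge3$, the smooth quadric $Q_0$ is connected, and the proof is complete.
\end{proof}

\begin{Theorem}\label{loc-lin}
Assume \eqref{convex}. Let $u$ be smooth near $(x_0,v_*)$ in $SM$ and vanish for $\rho\le0$. If $Xu$ agrees near $(x_0,v_*)$ with an element of $\mathcal P_m$, then $u$ agrees near that point with an element of $\mathcal P_{m-1}$.
\end{Theorem}

\begin{proof}
For $x$ near $x_0$ with $\rho(x)\le0$, the polynomial $f=Xu$ vanishes on an open set of directions, hence on the whole fiber. Propositions \ref{cap} and \ref{whole} extend $u$ to an admissible section of $\mathcal O(m-1)$ in a neighborhood of $Q$. This neighborhood contains $Z_x$ for all $x$ near $x_0$.
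\end{proof}

\section{The linear problem}\label{sec-lin}

\subsection{Finding a convex direction}
As in \cite[\S3.5]{DPSU}, extend the system to a slightly larger simple manifold $M_1$, in which an orbit that leaves $M$ does not return. Let $\mathcal G$ be the space of orbits in $SM_1^{\rm int}$. It is a connected manifold of dimension $2n-2$, parametrized by the strictly inward unit vectors over $\p M_1$. Let $\varpi:SM_1^{\rm int}\to\mathcal G$ be the projection. It is a submersion, and it embeds $S_xM_1$ as a submanifold $L_x$. There are no conjugate points \cite[Lemma A.9]{DPSU}, so
\begin{equation}\label{ncp}
T_\gamma L_x\oplus T_\gamma L_{x'}=T_\gamma\mathcal G\qquad\text{for distinct points $x,x'$ of $\gamma$.}
\end{equation}
We identify functions on $\mathcal G$ with first integrals of $X$.

\begin{Lemma}\label{expose}
Let $\mathcal U$ be a nonempty proper open subset of $\mathcal G$. There are an orbit $\gamma_0\notin\mathcal U$ and a function $b$ near it, with $b(\gamma_0)=0$ and $\{b<0\}\subset\mathcal U$, such that $d_vb\ne0$ along $\gamma_0$ except possibly at one point $(x_0,v_*)$.

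Near an exceptional point, $b$ is strictly convex in a fiber coordinate. The local minimum $\rho(x)=\min_vb(x,v)$ is smooth and satisfies $\rho(x_0)=0$, $d\rho(x_0)\neq0$ and \eqref{convex}.
\end{Lemma}

\begin{proof}
Take a coordinate ball in $\mathcal U$ whose boundary contains a point $\gamma_0\notin\mathcal U$. In suitable coordinates $q$ centered at $\gamma_0$, the function $b=q_1+N|q|^2$ satisfies $\{b<0\}\subset\mathcal U$ for every large $N$. By \eqref{ncp}, $dq_1$ annihilates $T_{\gamma_0}L_x$ for at most one point $x=x_0$. For large $N$, the fiber Hessian of $b$ is positive definite there. Hence $\rho$ is smooth and $d\rho(x_0)=d_xb\ne0$.

In the coordinates \eqref{graph}, the equation $Xb=0$ shows that $b_t\neq0$ and $Xb_z=-b_t$ at $(x_0,v_*)$. Along $\gamma_0$ we have $b=0$, and therefore $\rho\le-c|b_z|^2\le-c's^2$. This gives \eqref{convex}.
\end{proof}

\subsection{Reduction at the boundary}
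The next lemma is the version of \cite[Lemma 4.5]{DPSU} for arbitrary $m$.

\begin{Lemma}\label{jet}
If $f\in\mathcal P_m$ and $If=0$, there is $p\in\mathcal P_{m-1}$, vanishing on $\p(SM)$, such that $f-Xp$ vanishes there to infinite order.
\end{Lemma}

\begin{proof}
Let $r$ be a boundary defining function equal to the distance from $\p M$ near $\p M$. Suppose that $f=r^ja$ with $a\in\mathcal P_m$. By strict convexity, every point $(x,v)\in S(\p M)$ is a limit of short maximal orbits. On these,
\[
0=\int r^ja=\big(a(x,v)+o(1)\big)\int r^j .
\]
So $a=0$ on $S(\p M)$. A polynomial on the sphere that vanishes on an equator is divisible by the linear function defining it. Hence $a=(Xr)a'$ over $\p M$, with $a'\in\mathcal P_{m-1}$. Then $f-X(r^{j+1}a')/(j+1)$ is divisible by $r^{j+1}$ and has zero ray transform. Induction and Borel's lemma finish the proof.
\end{proof}

\subsection{Proof of Theorem \ref{linear}}\label{pf-lin}
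By Lemma \ref{jet}, we may assume that $f$ extends smoothly by zero to $M_1$. Integrating along orbits, we find $u\in C^\infty(SM_1)$ with $Xu=f$. Since $If=0$, we can take $u=0$ outside $SM$.

Call a point of $SM_1^{\rm int}$ \emph{regular} if $u$ agrees near it with an element of $\mathcal P_{m-1}$. The fibers are connected, so it suffices to prove that all points are regular. Let $\mathcal U$ be the set of orbits consisting of regular points. It is open, because the irregular set is compact, and it contains the orbits that miss $M$. Suppose that $\mathcal U\ne\mathcal G$, and take $\gamma_0$ and $b$ from Lemma \ref{expose}.

\emph{Step 1.} Consider a nonexceptional point of $\gamma_0$. It has a product neighborhood in which the fibers of $\{b<0\}$ are connected and contain a fixed open set. Hence $u=p$ on $\{b<0\}$ there, for a locally defined $p\in\mathcal P_{m-1}$. The polynomials $Xp$ and $f$ agree on an open part of each fiber, so $Xp=f$. Thus $u-p$ is a local first integral.

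Since $d_vb\neq0$, a nearby point of $\gamma_0$ is regular exactly when $u-p$ vanishes near it. Regularity is therefore locally constant on the nonexceptional part of $\gamma_0$. Both ends of $\gamma_0$ are regular, so all its nonexceptional points are. As $\gamma_0\notin\mathcal U$, the exceptional point $(x_0,v_*)$ exists and is irregular.

\emph{Step 2.} Near $(x_0,v_*)$, the fibers of $\{b<0\}$ are convex, and they are nonempty exactly over $\{\rho<0\}$. So there is $p\in\mathcal P_{m-1}$, defined over $\{\rho<0\}$, with $u=p$ on $\{b<0\}$. Again $Xp=f$.

Integrating this equation along orbits transversal to $\{\rho=0\}$, we see that $p$ is smooth up to $\rho=0$ in an open set of directions. Its coefficients are determined linearly by its values in finitely many of these directions. Hence they too are smooth up to $\rho=0$, and we may extend $p$ to an element of $\mathcal P_{m-1}$ near $x_0$.

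\emph{Step 3.} Fix a small $T>0$. By Step 1, $u=p$ near the two points of $\gamma_0$ at times $\pm T$ from $(x_0,v_*)$. Let $(x,v)$ be close to $(x_0,v_*)$, with $\rho(x)<0$. By \eqref{convex}, $\rho$ is concave along the orbit of $(x,v)$. It thus stays negative on $[0,T]$ or on $[-T,0]$. On that segment $u-p$ is constant, and hence zero.

So $u-p$ vanishes for $\rho\le0$ near $(x_0,v_*)$. By Theorem \ref{loc-lin}, this point is regular, a contradiction. \qed

\section{Rigidity theorems}\label{sec-rig}

\subsection{Proof of Theorem \ref{local}}
We use two results of \cite{DPSU}. They concern $I$ acting on pairs $[h,\omega]$ of a symmetric $2$-tensor and a $1$-form, through $f=h(v,v)+\omega(v)$. A pair is \emph{potential} if $f=Xp$, where $p$ has degree at most one and $H^1_0$ coefficients. It is \emph{solenoidal} if it is orthogonal to all potential pairs.

By \cite[Theorem 4.3(a)]{DPSU}, for a smooth simple system every solenoidal $L^2$ pair in the kernel of $I$ is smooth. Theorem \ref{linear} shows that it is potential, hence zero. Thus $I$ is s-injective on $L^2$ pairs. By \cite[Theorem 6.5]{DPSU}, there is $k$ such that every simple system with this property has a $C^k$ neighborhood in which the boundary action function determines the gauge class. \qed

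\subsection{The nonlinear local theorem}
Primes will mark the objects of a second system.

\begin{Theorem}\label{loc-non}
Let $(g,\alpha)$ be real analytic and $(g',\alpha')$ smooth near $x_0$, with $g=g'$ and $\Omega=\Omega'$ for $\rho\le0$. Assume \eqref{convex}. Near $(x_0,v_*)$, let $\varpi$ be the projection to the local orbit space of $X$. Let $\varpi'$ be a smooth map into the same space, with $X'\varpi'=0$, and with $\varpi'=\varpi$ for $\rho\le0$. Then there is a local diffeomorphism $\psi$ at $x_0$ such that
\begin{equation}\label{iso}
\psi^*g=g',\qquad\psi^*\Omega=\Omega',\qquad\varpi'=\varpi\circ d\psi,
\end{equation}
the last identity holding near $(x_0,v_*)$.
\end{Theorem}

\begin{proof}
Take analytic coordinates centered at $x_0$. Trivialize $Z$ and $Z'$ by the Gram--Schmidt frames, which agree for $\rho\le0$.

\emph{Complex geodesics.} The bundle $Z$ extends to $U\times Q$, where $U$ is a neighborhood of $0$ in $\C^n$. There $X$ defines a holomorphic foliation by curves. Near $Q=\{0\}\times Q$, the equation $\sum x^j\bar v^j=0$ defines a real submanifold $\mathcal N\supset Q$ of codimension two, transversal to the leaves. It inherits a complex structure from the foliation. Projection along the leaves is a holomorphic submersion $\Pi$ from a neighborhood of $Q$ to $\mathcal N$, and it commutes with complex conjugation.

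Near $(x_0,v_*)$, $\Pi$ identifies the real orbit space with the real points of $\mathcal N$. So $\varpi'$ satisfies \eqref{cauchy2} for the field $X'$ and real velocities near $v_*$. By Propositions \ref{cap} and \ref{whole}, it extends to an admissible map $\Pi'$ on a neighborhood of $Q$ in $Z'$. By the identity principle, $\Pi'$ also commutes with conjugation.

\emph{Recovery of points.} The normal bundle $N$ of $Q$ in $\mathcal N$ has fiber $\C^n/\C v$. It fits in the exact sequence
\[
0\to\mathcal O(-1)\to\mathcal O^{\oplus n}\to N\to0 .
\]
On a quadric of dimension at least two, $H^0(\mathcal O(-1))=H^1(\mathcal O(-1))=0$. Hence $H^0(Q,N)=\C^n$.

By \cite[\S10]{Do}, the holomorphic maps $Q\to\mathcal N$, with the compact-open topology, form a complex space $\mathcal H$. Its Zariski tangent space at the inclusion is $H^0(Q,T\mathcal N|_Q)$. Consider
\[
U\times\operatorname{Aut}(Q)\to\mathcal H,\qquad(y,a)\mapsto\Pi(y,a(\cdot)).
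\]
By the preceding computation, its differential at $(0,\mathrm{id})$ is an isomorphism. Since the source is smooth, it is a local isomorphism. Therefore, for $x$ near $x_0$,
\[
\Pi'(x,\cdot)=\Pi\big(\psi(x),a_x(\cdot)\big)
\]
with a unique pair $(\psi(x),a_x)$ near $(0,\mathrm{id})$. This pair is a holomorphic function of the values of $\Pi'(x,\cdot)$ at finitely many points, so it is smooth in $x$. By uniqueness it is real, and it equals $(x,\mathrm{id})$ for $\rho\le0$. In particular, $\psi$ is a local diffeomorphism.

\emph{Recovery of the system.} The map $\Phi(x,v)=(\psi(x),a_xv)$ takes $S'M$ to $SM$, and $\varpi'=\varpi\circ\Phi$ near $(x_0,v_*)$. It thus maps orbits to orbits. Since it covers $\psi$, we have $\Phi(x,v)=d\psi(v)/|d\psi(v)|_g$ there.

Let $\theta=g(v,dx)-\alpha$ on $SM$, so that $\iota_Xd\theta=0$. The forms $\Phi^*d\theta$ and $d\theta'$ are invariant under $X'$. They agree over $\{\rho<0\}$, which every nearby orbit meets, so they are equal. The form $\Phi^*\theta-\theta'$ is closed and annihilates vertical vectors. Hence it is locally pulled back from the base.

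Evaluating it on $X'$, we find that $|v|_{\psi^*g}-|v|_{g'}$ is linear in $v$ on an open cone. This function is analytic for $v\neq0$ and even, so it vanishes. Therefore $\psi^*g=g'$ and $\Phi=d\psi$. Now $\Phi^*d\theta=d\theta'$ gives $\psi^*\Omega=\Omega'$.
\end{proof}

\subsection{Proof of Theorem \ref{analytic}}
Let $(g',\alpha')$ be the second system. By \cite[Theorem 2.2 and Lemma 2.5]{DPSU}, after a gauge transformation the two systems have the same jets on $\p M$ and the same scattering relation. The latter means that orbits with the same entry vector have the same exit vector. Extend both systems by the analytic extension of $(g,\alpha)$ to a manifold $M_1$ on which both are simple. Their orbit spaces are identified through $\p M_1$, and $\varpi'=\varpi$ over $M_1^{\rm int}\setminus M$.

Call $(x,v)\in S'M_1^{\rm int}$ \emph{regular} if \eqref{iso} holds near it for some germ $\psi$ of a diffeomorphism into $M_1^{\rm int}$. In that case $T_\gamma L_{\psi(x)}=T_\gamma L'_x$ for $\gamma=\varpi'(x,v)$. By \eqref{ncp}, the germ $\psi$ is unique. Points outside $M$ are regular, with $\psi=\mathrm{id}$. Applying \eqref{ncp} to the second system, we see that $\psi(x)\in M$ whenever $x\in M$.

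We follow \S\ref{pf-lin} for the flow of $X'$. Suppose that some point is irregular. Take $\gamma_0$ and $b$ from Lemma \ref{expose}, applied to the open set of orbits consisting of regular points.

Near a nonexceptional point of $\gamma_0$, the fibers of $\{b<0\}$ are connected. By uniqueness, a single map $\psi$ satisfies \eqref{iso} on $\{b<0\}$. Both $\varpi'$ and $\varpi\circ d\psi$ are first integrals of $X'$. As in Step 1, all nonexceptional points are regular, and there is an irregular exceptional point $(x_0,v_*)$.

As in Step 2, we obtain a map $\psi$ on $\{\rho<0\}$ with $\psi^*g=g'$ and $\psi^*\Omega=\Omega'$. It extends to a diffeomorphism near $x_0$. Indeed, take a point $x_1$ in $\{\rho<0\}$ close to $x_0$, on the normal through $x_0$. The $g'$-geodesic segments from $x_1$ to points of $\{\rho<0\}$ near $x_0$ stay in $\{\rho<0\}$. So an extension is given by $\exp_{\psi(x_1)}\circ\, d\psi_{x_1}\circ(\exp'_{x_1})^{-1}$, with Riemannian exponential maps.

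Use this extension to place both systems on one neighborhood. The concavity argument of Step 3 gives $\varpi'=\varpi$ for $\rho\le0$ near $(x_0,v_*)$. By Theorem \ref{loc-non}, this point is regular, a contradiction.

Thus all points are regular. Since the fibers are connected, the germs define a map $\psi$ on $M_1^{\rm int}$ with $\psi^*g=g'$ and $\psi^*\Omega=\Omega'$. It is the identity outside $M$. A proper local diffeomorphism of an open ball is a diffeomorphism, so $\psi$ is one. The form $\alpha'-\psi^*\alpha$ is closed and vanishes on the connected set $M_1^{\rm int}\setminus M$. It therefore equals $d\varphi$ with $\varphi|_{\p M}=0$. \qed

\appendix
\section{Two Carleman estimates}

We use the semiclassical calculus and G\aa rding's inequality as in \cite[Chapter 4]{Zw}. Let $G(\eta)$ be real, with bounded derivatives of all positive orders. Put $E=e^{G(hD_z)/h}$, where $z$ ranges over $\R^{n-1}$ or a torus. Then
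\[
Ee^{il\cdot z}E^{-1}=e^{il\cdot z}\exp\Big(l\cdot\int_0^1\nabla G(hD_z+\tau hl)\,d\tau\Big).
\]
Suppose that $a(x,z)$ is admissible and integrable in a strip strictly wider than the range of $\nabla G$. Expanding $a$ in a Fourier integral or series, we see that $EaE^{-1}$ is an $h$-pseudodifferential operator in $z$ with symbol
\begin{equation}\label{conj}
a(x,z-i\nabla G(\eta))+O(h).
\end{equation}
If $\nabla G$ is a symbol of order $-1$, the same formula shows that $EaE^{-1}-a$ has order $-1$, and that the remainder in \eqref{conj} is $h$ times a symbol of order $-2$. Locally in $z$, these statements also hold when $a$ has polynomial growth. Indeed, such an $a$ is a polynomial times an integrable function, and $EzE^{-1}=z-i\nabla G(hD_z)$.

If $P=P_1+iP_2$ with $P_1,P_2$ symmetric, then
\begin{equation}\label{square}
\|PW\|^2=\|P_1W\|^2+\|P_2W\|^2+(i[P_1,P_2]W,W).
\end{equation}
The principal symbol of $ih^{-1}[P_1,P_2]$ is the Poisson bracket $\{p_1,p_2\}$.

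\subsection{Real velocities}
For $A\ge2$, consider the real boxes
\[
K=\{|s|\le\tfrac14,\ |t|\le1,\ |z|\le1\},\qquad K'=K\cap\{|t|\le1/A,\ |z|\le1/A\}.
\]
Put $\|u\|_{k,K}=\sum_{|\nu|\le k}\|\p_z^\nu u\|_{L^2(K)}/\nu!$.

\begin{Lemma}\label{carl1}
There are $A$ and $\varepsilon>0$, depending only on $n$, with the following property. Let $X$ be as in \eqref{graph}, with $F$ real for real $z$ and admissible for $|s|\le1/4$, $|t|\le1$, $|\Im z|\le1$. Assume that $|\p_x^\nu F|\le C_\nu\langle z\rangle^3$ there, with $C_\nu\le\varepsilon$ for $|\nu|\le2$. Then
\[
\|u\|_{k,K'}\le4^{-k}\|u\|_{k,K}+C^k\|Xu\|_{k,K}
\]
for all even $k\ge k_0$ and all $u\in C^\infty(K)$ vanishing near $|s|=1/4$. The constants $C$ and $k_0$ depend only on $n$ and the $C_\nu$.
\end{Lemma}

\begin{proof}
Take $h=1/k$ and $G=\log\langle\eta\rangle$. Then $|\nabla G|\le1/2$, and $E=(1-h^2\Delta_z)^{k/2}$ is a differential operator. Let
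\[
\phi=s^2-A\big((t-sz)^2+z^2\big),
\]
so that $X\phi=2s+F\cdot\phi_z$. Conjugating $-ihX$ by $Ee^{k\phi}$ gives
\begin{gather*}
P=-ihX+2is-i\nabla G(hD_z)\cdot hD_t+J,\\
J=(EFE^{-1}-F)\cdot hD_z+iE(F\cdot\phi_z)E^{-1}.
\end{gather*}
We apply $P$ to $W=Ee^{k\phi}w$ with $w\in C_0^\infty(K)$. Both $W$ and $JW$ are supported in $K$, so we may cut $J$ off on both sides. Let $\Psi^j$ denote the $h$-pseudodifferential operators in $z$ of order $j$ that depend smoothly on $x$. Then $J\in\Psi^0$, and its principal symbol is $O(\varepsilon A)$ in the symbol seminorms of order at most one.

The operator $T=ih^{-1}[P_1,P_2]+4P_2^2$ has the form
\[
T=\sum_{|\nu|\le2}T_\nu(hD_t)^\nu,\qquad T_\nu\in\Psi^{-|\nu|}.
\]
Its order function is $\mu=1+|\xi_t|^2\langle\eta\rangle^{-2}$. When $F=0$, we have $p_1=\xi_s+z\cdot\xi_t$ and $p_2=2s-\nabla G\cdot\xi_t$. The principal symbol of $T$ is then
\[
2+\frac{|\xi_t|^2}{\langle\eta\rangle^2}-2(2s-p_2)^2+4p_2^2\ \ge\ 2-16s^2+\frac{|\xi_t|^2}{\langle\eta\rangle^2}\ \ge\ \mu
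\]
over $K$. For general $F$ it changes by $O(\varepsilon A)\mu$. If $\varepsilon A$ is small, G\aa rding's inequality and \eqref{square} give $\|PW\|^2\ge h(TW,W)\ge ch\|W\|^2$ for small $h$. The norms $\|E\cdot\|$ and $\|\cdot\|_{k,K}$ are equivalent on $C_0^\infty(K)$ up to a factor $C^k$. Hence, for large $k$,
\begin{equation}\label{est1}
\|e^{k\phi}w\|_{k,K}\le C^k\|e^{k\phi}Xw\|_{k,K}.
\end{equation}
From here on, $C$ depends only on $n$.

Take $w=\chi_ku$, where $\chi_k(t,z)$ is an Ehrenpreis cutoff. It is supported in $|t|,|z|<1$, equals $1$ for $|t|,|z|\le1/2$, and satisfies $|\p^\nu\chi_k|\le(Ck)^{|\nu|}$ for $|\nu|\le k+1$. Multiplication by a function $a$ increases $\|\cdot\|_{k,K}$ by at most the factor $\sum_{|\nu|\le k}\sup|\p_z^\nu a|/\nu!$. For $\chi_k$ and $X\chi_k$, this factor is at most $C^k$.

On the support of $d\chi_k$ we have $\phi\le1-A/8$. Cauchy's estimates on polydiscs of radius $1/A$ bound the factor for $e^{k\phi}$ there by $(CAe^{-A/8})^k$. They bound the factor for $e^{-k\phi}$ on $K'$ by $(CA)^k$. So \eqref{est1} yields
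\[
\|u\|_{k,K'}\le(CA^2e^{-A/8})^k\|u\|_{k,K}+(CA^2)^k\|Xu\|_{k,K}.
\]
It remains to choose $A$ large, and then $\varepsilon$ small.
\end{proof}

\subsection{Complex velocities}
Write $x=(w,y)\in\C\times\R^{n-2}$ and $z=(\zeta,z')\in\C\times\C^{n-2}$. Put
\[
\mathbf B=\{|w|\le1,\ |y|\le1\},\qquad \mathbf D_r=\{|\zeta|\le r,\ \max_j|z'_j|\le1\}.
\]

\begin{Lemma}\label{carl2}
There are $\varepsilon,\vartheta\in(0,1)$, depending only on $n$, with the following property. Let $L$ be as in \eqref{normal}. Let $a,b,e,f$ be admissible on $\mathbf B\times\mathbf D_3$, with $\|a\|_{C^1}+\|b\|_{C^1}\le\varepsilon$ there. Suppose that $Lu=f$, where $u$ is admissible on
\[
(\mathbf B\times\mathbf D_1)\cup\big((\mathbf B\cap\{\Re w\le-\tfrac12\})\times\mathbf D_3\big).
\]
Then $u$ extends admissibly to $\{x=0,\ z'=0,\ |\zeta|\le1+\vartheta\}$.
\end{Lemma}

\begin{proof}
\emph{The weights.} Choose a smooth $\phi_0(w)$ on $|w|\le1$ with $\Delta\phi_0>0$, $\phi_0(0)=0$, and $\phi_0<-1$ on the arc $|w|=1$, $\Re w\ge-1/2$. A suitable harmonic function plus a small multiple of $|w|^2$ will do. Put $N=\max\phi_0+2$ and $\phi=\phi_0-N|y|^2$. Fix $r\le1/3$ so small that $\hess\phi(V,\bar V)>0$ on $\mathbf B$ whenever $V=\p_{\bar w}+z'\cdot\p_y$ with all $|z_j'|\le r$.

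Let $G(\eta)=G_1(\eta_1)+\sum_jG_2(\eta'_j)$, where $G_1(0)=G_2(0)=0$ and
\begin{gather*}
|G_1'|\le1,\qquad\max G_1=G_1(\eta_*)=N\ \text{ for some }\eta_*>0,\\
G_1(\eta_1)\le-\eta_1/2\ \text{ for large }\eta_1,\qquad -1\le G_2'\le0,\qquad G_2''>0 .
\end{gather*}
Restrict to the torus $\zeta=e^{i\theta_1}$, $z'_j=re^{i\theta'_j}$, and put $E=e^{G(hD_\theta)/h}$. Let $P$ be the conjugate of $-ihL$ by $Ee^{\phi/h}$. Since $\log3>1$, formula \eqref{conj} applies to its coefficients.

\emph{The estimate.} When $a=b=0$, the principal symbol of $P$ is
\[
p=\tfrac12(\Xi_1+i\Xi_2)+z'\cdot\Xi_y,\qquad\Xi=\xi+i\,d\phi,\qquad z'_j=re^{i\theta'_j+G_2'(\eta'_j)} .
\]
A direct computation gives
\[
\{p_1,p_2\}=\hess\phi(V,\bar V)+\sum_jG_2''(\eta'_j)\,|z'_j|^2\,|\Xi_{y_j}|^2 .
\]
Hence $\{p_1,p_2\}+|p|^2\ge c\langle\xi\rangle^2$ for $x\in\mathbf B$ and $\eta$ in any fixed ball. For general $a,b$ the left side changes by $O(\varepsilon)\langle\xi\rangle^2$, so the inequality persists for small $\varepsilon$.

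Choose a cutoff $\chi$ in the interior of $\mathbf B$, equal to $1$ near $0$, such that $\phi\le-1$ or $\Re w\le-1/2$ at each point of the support of $d\chi$. Put $W=Ee^{\phi/h}\chi u$. Write $u=\sum u_{k\nu}(x)\zeta^kz'^\nu$. The coefficients $u_{k\nu}$ are bounded in every $C^j(\mathbf B)$, and the Fourier coefficients of $W$ are
\[
\chi\,u_{k\nu}\,r^{|\nu|}e^{(\phi+G(hk,h\nu))/h}.
\]
So the part of $W$ with $(hk,h\nu)$ outside a ball, whose radius depends only on $n$, is $O(h^\infty)$ with all derivatives. G\aa rding's inequality and \eqref{square}, applied to the remaining part, give
\[
\|W\|\le Ch^{-1/2}\|PW\|+O(h^\infty)\le C\big\|Ee^{\phi/h}(\chi f+[L,\chi]u)\big\|+O(h^\infty).
\]

The Taylor coefficients of $f$ are $O(3^{-k})$, and so are those of $u$ where $\Re w\le-1/2$. Since $G_1(hk)/h\le k$, these terms contribute $O(e^{(N-2)/h})$. On the rest of the support of $d\chi$ we have $\phi+G(hk,h\nu)\le N-1$. Thus $\|W\|\le Ce^{(N-1)/h}$.

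\emph{Conclusion.} Take $h=\eta_*/k$, with $k$ large. On a ball about $0$ where $\chi=1$ and $\phi\ge-1/2$, we obtain
\[
\|u_{k\nu}\|_{L^2}\le Ce^{-k/(2\eta_*)}(3/r)^{|\nu|}.
\]
Interpolation with the uniform bounds on higher derivatives gives
\[
\|u_{k\nu}\|_{C^j}\le C_je^{-k/(4\eta_*)}(3/r)^{|\nu|}\qquad\text{for every }j.
\]
The Taylor series of $u$ therefore provides the extension whenever $1+\vartheta<e^{1/(4\eta_*)}$.
\end{proof}

\end{document}
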